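# Gas-liquid transition of the ultrasoft restricted primitive model from rigorous theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional ultrasoft restricted primitive model (URPM) has a first-order gas-liquid transition at every sufficiently low temperature. The full Coulomb interaction is retained, and no mean-field limit or loop expansion is used. The density of the coexisting liquid obeys the exact asymptotic law $\rho_{\rm l}^*\simeq(4/15\pi^2)[\ln(1/T^*)]^{5/2}$, while the gas density tends to zero. It follows that the one-loop theory is asymptotically exact for the liquid branch and fails by an exponentially large factor for the gas branch.

**Key words:** ultrasoft restricted primitive model, gas-liquid transition, correlation inequalities, Peierls estimate

**PACS:** 64.75.-g, 64.60.De, 05.70.Fh

The ultrasoft restricted primitive model (URPM) of Coslovich, Hansen and Kahl [1, 2] is a symmetric mixture of Gaussian charge clouds that interact through electrostatics alone. Simulations show gas-liquid coexistence with a strong dependence on the system size. An extrapolation that assumes Ising exponents gives $T_{\rm c}^*=0.0134$ [3]. Approximate theories also predict coexistence [4, 5]. In particular, Patsahan [6] derived a one-loop effective Hamiltonian, calculated the coexistence curve, and argued that the criticality is that of the hard-core restricted primitive model (RPM). However, the one-loop value $T_{\rm c}^*=0.0675$ is five times the simulated one. These theories obtain the transition from approximate free energies with no control of the error, so they do not establish its existence.

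Phase transitions have been proved for few continuum systems. Examples are the Widom-Rowlinson mixture [7], Kac models with a four-body repulsion [8] or with an attraction defined on a fixed grid [9], saturated interactions [10], and specially constructed radial potentials with integrable tails [11]. For charge-symmetric Coulomb systems, the thermodynamic limit [12] and the Debye-Hückel limit [13] are under rigorous control. To our knowledge, a gas-liquid transition has not been proved for any three-dimensional continuum fluid with purely electrostatic interactions.

Here we give such a proof for the URPM and find the low-temperature form of its coexistence curve. The result is stated in equations (23)–(25). We use the Ginibre inequality [14], which Fröhlich and Park [12] applied to charged systems, and contours of the Pirogov-Sinai type [15]. The transition is deduced from a forbidden interval of densities, as in [16]. There the argument relies on reflection positivity. We replace that property with two inequalities, (10) and (11), for regions bordered by gas and by liquid.

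The polyions carry charges $\pm Q$ distributed with the density $g(x)=(2\pi)^{-3/2}e^{-x^2/2}$. Lengths are measured in units of the radius $\bar\sigma=\sigma/2$, and the pair potential is $\pm Q^2\,{\rm erf}(r/2)/r$. As in [3, 6], $T^*=k_{\rm B}T\sqrt\pi\bar\sigma/Q^2$ and $\rho^*=\rho\sigma^3$. Let $G_0$ be the potential between like charges divided by $k_{\rm B}T$. Its Fourier transform is

$$\tilde G_0(k)=\frac{e^{L-k^2}}{k^2},\qquad L=\ln\frac{4\pi^{3/2}}{T^*}.\tag{1}$$

Let $z$ be the activity of either species with the self-energy included, i.e., $z=\bar\sigma^3e^{\bar\nu}$ in the notation of [6]. The grand partition function in a cube $\Lambda$ has the exact sine-Gordon form

$$\Xi_\Lambda=\mathbb E\exp\Big(2z\int_\Lambda\cos\phi\Big),\tag{2}$$

where $\phi$ is the centred Gaussian field with covariance $G_0$. Thus $\phi=g*\psi$, where $\psi$ has covariance $e^L/k^2$, and $\phi$ is almost surely an entire function. The pressure divided by $k_{\rm B}T$ is $p(z)=\lim|\Lambda|^{-1}\ln\Xi_\Lambda$. It is convex, $p(0)=0$, $0\le p'\le2$, and the total density is $\rho=zp'(z)$. Imposing $N_+=N_-$ amounts to averaging (2) over shifts $\phi\to\phi+\theta$. The range $|\theta|\le1/|\Lambda|$ shows that this does not change $p$.

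Throughout, $L$ is sufficiently large and, unless stated otherwise, $0<z\le L^{5/2}$. The letters $C,c$ denote positive absolute constants. Terms $o(|\Lambda|)$ refer to fixed $L,z$ and are uniform in all subsets of $\Lambda$ that occur. We set

$$w=\lceil L^{0.501}\rceil,\quad \ell=L^{0.498},\quad H=L^{3/4},\quad s=L^{0.998},\quad\delta=\exp(-L^{0.001}),$$

$$t_0=e^{-L}\ <\ t_1=e^{2s-L}\ <\ t_2=e^{-2H}\ <\ m=L^{10}.$$

Space is divided into unit *cells* $\Delta$ and into *blocks* $B$ of side $w$. Two blocks are adjacent if their closures meet. The cube $\Lambda$ is a union of blocks, and $\#D$ is the number of blocks in a set $D$.

We start with the correlation inequalities. Consider weights

$$Y=\exp\Big(2\int z(x)\cos\phi-q/2\Big),$$

where $z(x)\ge0$ and $q$ is a sum or an integral of squares of linear functionals of the field. We call the terms of $q$ *pins*. Put $F(Y)=\ln\mathbb EY$, and let $\langle\cdot\rangle_Y$ be the normalized average with weight $Y$. For $q=\int t(x)\phi^2$ we write $F[z,t]$. For any covariance of the field, the Ginibre inequality gives

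$$F(YY_1Y_2)+F(Y)\ge F(YY_1)+F(YY_2).\tag{3}$$

Indeed, write two copies of the field as $a+b$ and $a-b$. Their joint weight is $e^{-q(a)-q(b)}\exp(4\int z\cos a\cos b)$. The differences of $\cos\phi$ and of $-\phi^2$ between the copies are $-2\sin a\sin b$ and $-4ab$, and likewise for other linear functionals. After expansion of the exponential, the covariance of any two such observables is a sum of squares. Integration over two coupling constants yields (3).

The *cost* of adding pins is the resulting decrease of $F$. By (3), it is at most the cost computed in the Gaussian measure defined by the pins already present. In that measure, adding $q$ costs at most $\langle q\rangle/2$. A pin $tX^2$ on a functional $X$ of variance $v$ costs $\frac12\ln(1+tv)$. Raising its strength from $t$ to $t'$ costs at most $\frac12\ln(t'/t)$.

Each weight is a positive mixture of exponentials $e^{i\psi(\mu)}$. Hence $\mathbb EY$ increases when the covariance decreases, and $\langle e^{\psi(\mu)}\rangle_Y\le\mathbb Ee^{\psi(\mu)}$. Expanding the last inequality, or averaging it over Gaussian $\mu$, gives for every nonnegative quadratic form

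$$\langle q\rangle_Y\le\mathbb Eq,\qquad\langle e^q\rangle_Y\le\mathbb Ee^q.\tag{4}$$

Let $p(z,t)=\lim|\Lambda|^{-1}F[z1_\Lambda,t1_\Lambda]$. Suppose that $(z(x),t(x))$ is constant on cells, has bounded support, and takes values that are totally ordered componentwise. Then

$$F[z,t]\le\int p\big(z(x),t(x)\big)\,{\rm d}x.\tag{5}$$

To see this, switch on the successive values one after another, each cell by cell in lexicographic order. By (3), each increment of $F$ is at most its limit when the previous value fills space and the new value fills all preceding cells. In the bulk of a large uniform cube the increments tend to these limits. This proves both the existence of $p(z,t)$ and (5). It is the usual ordering argument for supermodular functions [17].

Next, we need estimates for the pinned Gaussian field. Uniform pins of strength $t$ give the covariance $\tilde G_t=\tilde G_0/(1+t\tilde G_0)$, and $p(0,t)=-f(t)$, where

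$$f(t)=\frac1{4\pi^2}\int_0^\infty k^2\ln\big(1+t\tilde G_0\big)\,{\rm d}k,\qquad f'(t)=\tfrac12G_t(0).\tag{6}$$

For large $\lambda$, one has $f(e^{\lambda-L})=\lambda^{5/2}/30\pi^2+O(\lambda^{3/2}\ln\lambda)$. With $\rho_0=L^{5/2}/30\pi^2$, we therefore have

$$f(t_0)\le C,\qquad f(t_1)\ge cL^{2.495},\qquad f(t_2),\ f(m)=\rho_0+O(L^{9/4}).\tag{7}$$

For $t_0\le t\le m$,

$$|G_t(x)|\le CL^{3/2}t^{-1}e^{-c|x|/\sqrt L}.\tag{8}$$

Moreover, if the pins have strength at least $t$ on a ball of radius $r\ge w$ about $x$, then

$${\rm Var}\,\phi(x)\le G_t(0)+CL^5t^{-1}e^{-cr/\sqrt L}.\tag{9}$$

To prove (8), put $b=te^L\in[1,e^{2L}]$ and $K=tG_t$, so that $\tilde K=(1+\zeta e^\zeta/b)^{-1}$ with $\zeta=k\cdot k$. Let $|{\rm Im}\,k|\le c/\sqrt L$. For $|{\rm Re}\,k|\le2\sqrt L$, either $|\zeta|\le1/4$ or $|\arg(\zeta e^\zeta)|<\pi/2$, and in both cases $|\tilde K|\le2$. For larger $|{\rm Re}\,k|$, $|\tilde K|\le2e^{-|{\rm Re}\,k|^2/2}$. A shift of the integration contour gives (8).

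For (9), note that pins act as observations of $\phi$ with white noise of intensity $1/t(x)$. The variance is thus at most the mean square error of any linear estimator. For uniform pins the optimal kernel is $K$, with error $G_t(0)$. We use $\chi(\cdot/r)K$ instead. Here $\chi$ is a Gevrey cutoff supported in the unit ball, equal to $1$ for $|x|\le1/2$, with $|\tilde\chi(k)|\le C\exp(-|k|^\alpha)$ and $\alpha=0.9995$. With $d=[1-\chi(\cdot/r)]K$, the error increases by

$$t^{-1}\int(1+t\tilde G_0)\,|\tilde d|^2\,\frac{{\rm d}k}{(2\pi)^3}.$$

The function $W=(1+k^2)/(k^2+be^{-k^2})$ satisfies $1/b\le W\le2$ and $|\nabla\ln W|\le C\sqrt L$. Hence

$$|\ln W(k+k')-\ln W(k)|\le C\min(\sqrt L|k'|,L)\le CL^{1-\alpha/2}|k'|^\alpha\le\tfrac12(r|k'|)^\alpha.$$

Since $0\le1-\tilde K\le W$ and $\chi(0)=1$, it follows that $|\tilde d|\le CW$. Therefore $t\tilde G_0|\tilde d|^2\le C\|d\|_1(1+k^{-2})\tilde K$, and the increase is at most $Ct^{-1}(\|d\|_2^2+L^{3/2}\|d\|_1)$. Now (9) follows from (8).

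Our first main inequality controls the Coulomb interaction across an empty layer. *Let $D_1$ be a finite union of blocks, let $J$ be the layer of outside blocks adjacent to it, and let $D_2$ be a finite union of blocks outside $D_1\cup J$. If the weights $Y_i$ are given by functions $z(x),t(x)\le m$ supported in $D_i$, then*

$$F(Y_1Y_2)\le F(Y_1)+F(Y_2)+C|J|.\tag{10}$$

For the proof, let $\Omega_1=\{{\rm dist}(x,D_1)\le w/4\}$ and $\Omega_2=\{{\rm dist}(x,D_1)\ge3w/4\}$. For $x\in D_i$, replace $\phi(x)$ by $\int_{\Omega_i}g(x-y)\psi(y)\,{\rm d}y$. The difference has variance at most $Ce^{L-r^2/4}$, where $r=\max(w/4,{\rm dist}(x,J))$. By Jensen's inequality and (4), each $F$ in (10) changes by at most $Cme^{L-w^2/256}|J|\le|J|$. We may thus assume that $Y_i$ depends only on $\psi$ in $\Omega_i$.

Choose cutoffs $0\le\chi_i\le1$ with disjoint supports and $|\nabla^2\chi_i|\le C$, such that $\chi_i=1$ within unit distance of $\Omega_i$. Then $J_i={\rm supp}\,\nabla\chi_i\subset J$. For any functions $v_1,v_2$, integration by parts gives

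$$\int|\nabla(\chi_1v_1+\chi_2v_2)|^2\le\sum_i\Big(\int|\nabla v_i|^2+C\int_{J_i}v_i^2\Big).$$

Let $h_i$ be the harmonic extension of $\psi$ from $\Omega_i$, i.e., its conditional expectation. Put $q_i=Ce^{-L}\int_{J_i}h_i^2$. We use the variational formula

$${\rm Var}\,\psi(\mu)=\sup_v\Big[2\int v\,{\rm d}\mu-e^{-L}\int|\nabla v|^2\Big]$$

with $v=\chi_1v_1+\chi_2v_2$ and $v_i$ harmonic outside $\Omega_i$. For charges $\mu_i$ supported in $\Omega_i$, it gives

$${\rm Var}\,\psi(\mu_1+\mu_2)\ge{\rm Var}_{q_1}\psi(\mu_1)+{\rm Var}_{q_2}\psi(\mu_2),$$

where ${\rm Var}_{q_i}$ refers to the Gaussian measure with pins $q_i$. Monotonicity in the covariance now yields

$$\mathbb EY_1Y_2\le\prod_i\frac{\mathbb E\,Y_ie^{-q_i/2}}{\mathbb E\,e^{-q_i/2}}\le\prod_ie^{\mathbb Eq_i/2}\,\mathbb EY_i.$$

For $x\in J_i$, the mean value property shows that $h_i(x)$ is the conditional expectation of the average of $\psi$ over a unit ball. Hence $\mathbb Eh_i(x)^2\le Ce^L$ and $\mathbb Eq_i\le C|J|$. This proves (10).

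The second main inequality concerns a region with a pinned border. *Let $V\subset\Lambda$ be a union of blocks, let $S$ consist of its blocks adjacent to its complement, and let $O=\Lambda\setminus V$. Let $t(x)$ equal $m$ on $S$, take values in $\{0\}\cup[t_0,m]$ on $O$, and vanish elsewhere. Then*

$$F[z1_V,t]\le p(z)|V|-\int_Of(t(x))\,{\rm d}x+C|{\rm supp}\,t|+o(|\Lambda|).\tag{11}$$

Thus the pins outside $V$ pay their full bulk cost, whichever phase occupies $V$.

Put $V_0=V\setminus S$, $N=O\cup S$ and $r(x)={\rm dist}(x,\mathbb R^3\setminus N)$. On $O$ we have ${\rm dist}(x,V_0)\ge\max(w,{\rm dist}(x,S))$. Therefore $\int_Oe^{-cr(x)/\sqrt L}\,{\rm d}x$, multiplied by any fixed power of $L$, is at most $|S|+o(|\Lambda|)$. Points within distance $w$ of $\partial\Lambda$ contribute $o(|\Lambda|)$ throughout. In this proof, $\lesssim$ and $\gtrsim$ denote inequalities up to $C|{\rm supp}\,t|+o(|\Lambda|)$. By (3),

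$$F[z1_V,t]\le F[z1_V,m1_N]+\big(F[0,t]-F[0,m1_N]\big).\tag{12}$$

We evaluate the bracket along the path $\max(t,\theta1_N)$, $0\le\theta\le m$. By (3), the part $\theta\le t_0$ costs at most $-F[0,t_01_N]\lesssim-F[0,t_01_O]$. Apply (10) to $V_0$ and $O$, and then use (5):

$$-f(t_0)|\Lambda|\lesssim F[0,t_01_{O\cup V_0}]\lesssim F[0,t_01_O]-f(t_0)|V_0|.$$

This part therefore costs $\lesssim f(t_0)|O|$. For $\theta>t_0$, the derivative of the cost is $\frac12\int{\rm Var}\,\phi(x)\,{\rm d}x$ over the points of $O$ with $t(x)<\theta$. Equations (6) and (9) give

$$F[0,t]-F[0,m1_N]\lesssim\int_O\big[f(m)-f(t(x))\big]\,{\rm d}x.\tag{13}$$

For the first term in (12), inequalities (3) and (5) give

$$F[z1_V,m1_N]\le F[z1_\Lambda,m1_N]-X\le p(z)|V_0|+p(z,m)|N|-X,$$

where $X=F[z1_O,m1_N]-F[0,m1_N]$. Define $M(D)=\ln\mathbb E_m\exp(2z\int_D\cos\phi)$, where $\mathbb E_m$ has covariance $G_m$. The field pinned only on $N$ is the sum of a field with covariance $G_m$ and an independent Gaussian field $\xi$. The variance of $\xi(x)$ is bounded by the last term of (9). Jensen's inequality gives $X\ge M(O)-2z\int_O\mathbb E|\xi|\gtrsim M(O)$.

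Switching off the covariance between $O$ and $V$ linearly, and integrating by parts in the Gaussian measure, we obtain from (8)

$$M(\Lambda)-M(O)-M(V)\le4z^2\int_O\int_V|G_m(x-y)|\,{\rm d}x\,{\rm d}y\le CL^8m^{-1}|S|.$$

Let $\bar p=\lim M(\Lambda)/|\Lambda|$. The argument for (5) gives $M(V)\le\bar p|V|$, and (3) gives $\bar p\ge p(z,m)+f(m)$. Hence $X\gtrsim[p(z,m)+f(m)]|O|$. Since $p(z,m)\le p(z)$, we get $F[z1_V,m1_N]\lesssim p(z)|V|-f(m)|O|$. Together with (12) and (13), this proves (11).

We now identify the two phases locally. A cell is *liquid* if $\sup_\Delta|\nabla\phi|\le e^H$, *gaseous* if $\sup_\Delta|\nabla\phi|>e^{L/2-s}$, and *intermediate* otherwise. Its *defect* is $\int_\Delta(1-\cos\phi)$, $0$ and $1$, respectively. To control large fields, define the following sum over multi-indices:

$$\omega(x)=e^{-L}\sum_\nu\frac{|\partial^\nu\nabla\phi(x)|^2}{2^{|\nu|}\,\nu!}.$$

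A block is *regular* if $\int_B\omega\le L^{10}$. Relative to the Gaussian measure, the quadratic form $\int\omega$ has symbol $e^{-k^2/2}$. Hence $\int_D\omega$ has eigenvalues at most $1$ and trace at most $|D|$. In the state (2), inequality (4) gives

$$\Big\langle\exp\Big(\frac14\int_D\omega\Big)\Big\rangle\le e^{|D|}.\tag{14}$$

Each cell of a regular block contains a point where $\omega\le L^{10}$. The Taylor series at that point and the Schwarz inequality yield

$$|\nabla\phi(x+\zeta)|\le CL^5e^{L/2+2|\zeta|^2},\qquad x\in B,\quad\zeta\in\mathbb C^3.\tag{15}$$

Let $\Phi$ be the Taylor polynomial of $\phi$ of degree $20w^2$ about the centre of $B$. Cauchy's estimate at radius $2w$ shows that $\Phi$ and $\nabla\Phi$ approximate $\phi$ and $\nabla\phi$ on $B$ to within $e^{-L}$. For a cell in $B$, put $Z_\Delta=\{x\in\Delta:\max_j|\partial_j\Phi|<e^{H/2}\}$. Then

$$\Big|\int_\Delta\cos\phi\Big|\le|Z_\Delta|+Cw^2e^{-H/2}.\tag{16}$$

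Indeed, split $\Delta\setminus Z_\Delta$ according to the first $j$ with $|\partial_j\Phi|\ge e^{H/2}$. A line in direction $j$ meets the $j$th part in $O(w^2)$ intervals on which $\partial_j\Phi$ is monotone. Integration by parts bounds the integral over each interval by $4e^{-H/2}$.

Three properties of regular blocks follow.

(i) *The non-liquid cells of a regular block contribute at most $L^{-0.248}w^3$ to $\int_B\cos\phi$.*

Let $P\not\equiv0$ be a polynomial of degree at most $n$. Put $u_0=\ln|P|$, and let $u_j(x)$ be the maximum of $u_{j-1}$ over real shifts of $x_j$ by at most $1$. As a function of complex $x_j$, $u_{j-1}$ is subharmonic and grows at most as $n\ln|x_j|$. On almost every line, its Riesz measure $\mu$ therefore has mass at most $n$, and

$$u_j-u_{j-1}\le\int\ln\big(1+|x_j-\zeta|^{-1}\big)\,{\rm d}\mu(\zeta).$$

Hence $\int_B(u_3-u_0)\le Cnw^2\ln w$. In a non-liquid cell, $u_3-u_0\ge H/3$ on $Z_\Delta$ for one of the three polynomials $P=\partial_j\Phi$. These sets $Z_\Delta$ thus have total volume at most $Cw^4H^{-1}\ln w$, and (16) gives (i).

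(ii) *If $|\nabla\phi|\le e^H$ on a subset of volume at least $\delta$ of a cell $\Delta$ in a regular block, then no cell within distance $\ell$ of $\Delta$ is gaseous.*

Take a point $y$ of such a cell. By polar integration, some ray from $y$ meets the subset in length at least $\delta'=\delta/(16\pi\ell^2)$. Choose $n=\lceil s\rceil$ points of this intersection, separated by at least $\delta'/n$, and interpolate $\partial_j\phi$ at them. The Lagrange formula, with its remainder bounded by (15) on discs of radius $6\ell$, gives

$$|\partial_j\phi(y)|\le ne^H(2\ell n/\delta')^n+CL^5e^{L/2+128\ell^2}3^{-n}\le\tfrac12e^{L/2-s}.$$

This proves (ii).

Call a block *good* if it is regular and its total defect is less than $L^{1.3}$.

(iii) *Each good block is of one of two types, and adjacent good blocks have the same type. A gas block has no liquid cell and satisfies $|\int_B\cos\phi|\le2\delta w^3$. A liquid block has no gaseous cell and satisfies*

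$$\int_B\cos\phi\ge(1-2L^{-1/5})w^3,\qquad\sup_B|\nabla\phi|\le\exp(L^{0.97}).$$

Since $\ell^3\gg L^{1.3}$, every point of a good block lies within $\ell/4$ of a liquid or a gaseous cell of that block. By (ii), cells of these two kinds are more than $\ell$ apart. By connectedness, only one kind occurs in a good block or in two adjacent good blocks. In a gas block, (ii) forces $|Z_\Delta|<\delta$ for every cell, and (16) applies.

In a liquid block, the first bound follows from the definition of the defect. For the second we use the Brudnyi-Ganzburg inequality [18]: if $E$ fills a fraction at least $1-\theta$ of a convex body $B\subset\mathbb R^3$ and $\deg P\le n$, then

$$\sup_B|P|\le T_n\Big(\frac{1+\theta^{1/3}}{1-\theta^{1/3}}\Big)\sup_E|P|,$$

where $T_n$ is the Chebyshev polynomial. For small $\theta$ the factor is at most $\exp(3n\theta^{1/6})$. Take $P=\partial_j\Phi$, $\theta=L^{-1/5}$, and $E$ the union of the liquid cells. Since $H+60w^2L^{-1/30}\ll L^{0.97}$, this proves (iii).

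These estimates already determine the pressure to leading order:

$$p(z)=\max(0,\,2z-\rho_0)+O(L^{2.252}).\tag{17}$$

For the lower bound, $p\ge0$, and Jensen's inequality with (8) gives

$$p(z)\ge p(z,m)\ge2z-f(m)-1.\tag{18}$$

For the upper bound, (14) shows that with probability at least $1/2$ the fraction of irregular blocks is below $1/L$. On this event, fix the union $A$ of liquid cells, for which there are at most $2^{|\Lambda|}$ choices. By (i), the weight in (2) is at most $\exp(2z|A|+CL^{2.252}|\Lambda|)$.

Let $x_\Delta$ be the centre of $\Delta$. On a liquid cell, the pin $2t_2\int_\Delta[\phi-\phi(x_\Delta)]^2$ is at most $6$, so it can be inserted at the price of a constant factor. We then drop the restriction to the event and add the pins $m'\phi(x_\Delta)^2$, with $m'=L^{30}$, at a cost of at most $CL$ each. The two pins together dominate $t_2\int_\Delta\phi^2$. Finally, $F[0,t_21_A]\le-f(t_2)|A|$ by (5), and (17) follows from (7).

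Equation (17) still allows a steep but smooth crossover. To exclude it, we need a Peierls estimate. Call a block *bad* if it is not good or lies outside $\Lambda$. Call it *correct* if it is neither bad nor adjacent to a bad block. *Contours* are the connected components of the set of incorrect blocks. The *extent* of a contour is the longest side of its bounding box, counted in blocks. Let $\Gamma_n$ be the union of those blocks of $\Lambda$ that belong to contours of extent at least $n$, including the infinite contour. *For all $n$ and $\Gamma$, the state (2) satisfies*

$${\rm Prob}(\Gamma_n=\Gamma)\le\exp\big[-L^3\,\#\Gamma+o(|\Lambda|)\big].\tag{19}$$

The proof uses one geometric fact. For a finite connected set of blocks, the adjacent blocks in the infinite component of its complement form a connected set [19]. Suppose that a path joins two correct blocks, and that both lie in the exterior of every contour it meets. The path can then be diverted around each of these contours through correct blocks. By (iii), its ends have the same type.

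Assume $\Gamma_n=\Gamma$. Call a block of $\Lambda\setminus\Gamma$ a border block if it is adjacent to $\Gamma$ or to the outside of $\Lambda$. Such a block is correct. It lies in the exterior of every contour of extent below $n$, because it touches a contour of larger extent. Hence all border blocks of one component of $\Lambda\setminus\Gamma$ have the same type.

Let $V$ be the union of the components with liquid border, and let $S$ be that border. Let $S'$ be the border of the other components and $V'$ their remainder. Let $S^+$ consist of $S$ and the blocks adjacent to it, all of which are liquid blocks. Finally, let $U$ consist of the blocks of $\Lambda$ within two steps of $\Gamma$ or of the outside. Then $\#U\le125\,\#\Gamma+o(|\Lambda|)$.

By (14), the probability that at least $\#\Gamma/L$ blocks of $\Gamma$ are irregular is at most $\exp(-L^8\#\Gamma)$. In the remaining case we fix the kinds of all cells in $U$, in at most $3^{|U|}$ ways. This determines $V$ and $V'$. It also determines the unions $A$ and $I$ of the liquid and the intermediate cells in $\Gamma$.

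Every block of $\Gamma$ is bad or adjacent to a bad block of the same contour. Thus $\Gamma$ contains at least $\#\Gamma/30-o(|\Lambda|)$ regular bad blocks, and

$$|I|+\int_A(1-\cos\phi)\ge L^{1.3}\,\#\Gamma/30-o(|\Lambda|).$$

By (18), the number $\kappa=p(z)+f(m)+1$ is at least $2z$. It is also at least $2f(t_1)$. Hence $2z\cos\phi\le\kappa-f(t_1)(1-\cos\phi)$. Using (i) and (7), we find

$$2z\int_{\Gamma\cup S'}\cos\phi\le\kappa|A|+f(t_1)|I|-cL^{3.795}\#\Gamma+CL^{3.755}\#U+o(|\Lambda|).\tag{20}$$

It remains to bound the expectation of $\exp(2z\int_{V\cup V'}\cos\phi)$ on the chosen event. We do so by replacing the indicator of the event with pins. Let $t(x)$ equal $t_2$ on $A$, $t_1$ on $I$, $m$ on $S$, and zero elsewhere. On $A\cup I$ we proceed as in the proof of (17), at a cost of $CL$ per cell.

On $S^+$ we use the lattice of spacing $a=1/\lceil4\sqrt L\rceil$. Put $h_\Delta=H$ for liquid cells and $h_\Delta=L^{0.97}$ for intermediate cells. Before dropping the indicator, we insert the pin $e^{-2h_\Delta}[\phi(y)-\phi(x_\Delta)]^2$ for each lattice point $y\in\Delta$. By (iii), it is at most $3$ on the event. After dropping the indicator, we raise all these pins to strength $m'$ and add $m'\phi(x_\Delta)^2$. The total cost per block is at most

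$$CL^{3/2}\big(w^3H+L^{1.3}L^{0.97}\big)\le CL^{3.77}.$$

Now ${\rm Var}\,\phi(y)\le4/m'$ at every lattice point of $S^+$.

For $x\in S$, interpolate $\phi(x)$ from the $2j$ nearest lattice nodes in each direction, with $j=\lceil L\rceil$. All the nodes lie in $S^+$. In one dimension, the absolute Lagrange weights sum to at most $2j^2$, and the error for $e^{ikx}$ is at most $(a|k|)^{2j}$. By (1), the three-dimensional interpolation error has variance at most $Cj^8e^L(2ja^2)^{2j}\le e^{-L}$. Hence ${\rm Var}\,\phi(x)\le CL^{12}/m'\le1/m$, and adding $m\int_S\phi^2$ costs at most $|S|$.

Removing surplus pins can only increase $F$. The expectation in question is therefore at most $\exp\{F[z1_{V\cup V'},t]+CL^{3.77}\#U\}$. We separate $V'$ by (10), bound its contribution by (5), and apply (11) to the rest:

$$F[z1_{V\cup V'},t]\le p(z)\big(|V|+|V'|\big)-f(t_2)|A|-f(t_1)|I|+C|U|+o(|\Lambda|).$$

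Add (20), and note that $\kappa-f(t_2)\le p(z)+CL^{9/4}$ by (7). The terms with $|I|$ cancel. The event thus contributes to $\Xi_\Lambda$ at most

$$\exp\big[p(z)|\Lambda|-cL^{3.795}\#\Gamma+CL^{3.77}\#U+o(|\Lambda|)\big].$$

Summing over the $3^{|U|}$ choices and dividing by $\Xi_\Lambda=\exp[p(z)|\Lambda|+o(|\Lambda|)]$ proves (19).

We now deduce a forbidden interval of densities. Each component of $\Gamma_n$ either contains at least $n$ blocks or touches $\partial\Lambda$. At most $C^k$ connected sets of $k$ blocks contain a given block. Therefore (19) gives

$$\big\langle e^{L^3\#\Gamma_n/2}\big\rangle\le\exp\Big[\#\Lambda\sum_{k\ge n}C^ke^{-L^3k/2}+o(|\Lambda|)\Big],$$

and, by Jensen's inequality,

$$\limsup_\Lambda\ \langle\#\Gamma_n\rangle/\#\Lambda\le e^{-L^2n}.\tag{21}$$

Divide $\Lambda$ into boxes of $R^3$ blocks, and let $X_i$ be the mean of $\cos\phi$ over the $i$th box. Call a block covered if it lies in the bounding box of a contour of extent below $R$. As $|\Lambda|\to\infty$, the expected fraction of covered blocks is at most $\sum_nn^3e^{-L^2n}\le2e^{-L^2}$, by (21). The expected fraction of boxes that meet $\Gamma_R$ is at most $R^3e^{-L^2R}$.

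In any other box, the geometric fact above shows that all uncovered blocks are correct and of one type. By (iii), the distance of $X_i$ from the set

$$\mathcal K=[-2\delta,2\delta]\cup[1-2L^{-1/5},1],$$

averaged over the boxes and the state, is thus at most $4e^{-L^2}+2R^3e^{-L^2R}$ in the limit.

Suppose that $p$ is differentiable at $z$, and let $v=R^3w^3$. Apply (5), which holds for all activities, with the values $z\pm h$ in the individual boxes. Summing over all choices of signs gives

$$\Big\langle\exp\Big(hv\sum_i|2X_i-p'(z)|\Big)\Big\rangle\le2^{|\Lambda|/v}\exp\big[h\,\eta(h)|\Lambda|+o(|\Lambda|)\big],$$

where $\eta(h)\to0$ as $h\to0$. By Jensen's inequality, the average of $|2X_i-p'(z)|$ is asymptotically at most $\eta(h)+(hv)^{-1}\ln2$. Let $R\to\infty$ and then $h\to0$. We find that $p'(z)/2$ lies within $4e^{-L^2}$ of $\mathcal K$. At every point of differentiability, therefore,

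$$p'(z)\le6\delta\qquad\text{or}\qquad p'(z)\ge2-6L^{-1/5}.\tag{22}$$

By convexity, there is $z_{\rm t}\in[0,L^{5/2}]$ such that the first alternative holds below $z_{\rm t}$ and the second above it. Integration gives $p(L^{5/2})=2(L^{5/2}-z_{\rm t})+O(L^{2.3})$. Comparison with (17) yields $2z_{\rm t}=\rho_0+O(L^{2.3})$. Thus $z_{\rm t}$ is an interior point, and $p'$ jumps there. By convexity, the second alternative persists for all larger $z$.

A lower bound on the gas density comes from ion pairs. Convexity gives $z_{\rm t}p'(z_{\rm t}-0)\ge p(z_{\rm t})$, and (5) gives $p\ge\ln\Xi_\Delta$ for a unit cell. We keep only the empty configuration and one neutral pair. Since $G_0(0)-G_0(x)\le Ce^Lx^2$, we have $\Xi_\Delta\ge1+cz^2e^{-3L/2}$.

We have thus proved the following result. *There is $T_0^*>0$ such that, for every $0<T^*<T_0^*$, the URPM has a first-order phase transition at an activity*

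$$z_{\rm t}=\frac{L^{5/2}}{60\pi^2}\big[1+O(L^{-1/5})\big],\qquad L=\ln\frac{4\pi^{3/2}}{T^*}.\tag{23}$$

*At this point the density jumps from $\rho_{\rm g}^*$ to $\rho_{\rm l}^*$, where*

$$\rho_{\rm l}^*=\frac{4}{15\pi^2}\,L^{5/2}\big[1+O(L^{-1/5})\big],\tag{24}$$

$$cL^5\,T^{*3/2}\le\rho_{\rm g}^*\le\exp\big(-\tfrac12L^{0.001}\big).\tag{25}$$

These formulas provide an exact test of the one-loop theory [5, 6]. In our notation that theory reads $\ln2z=\ln\rho+f'(\rho)$ and $p=\rho+\rho f'(\rho)-f(\rho)$. As $T^*\to0$, its liquid coexists at vanishing pressure, so that $\rho\simeq2z\simeq\rho_0$. Its gas has $\rho\simeq2ze^{-f'(0)}$, with $f'(0)=1/(2T^*)$. Table 1 compares these values with (23)–(25).

**Table 1.** Gas-liquid coexistence in the URPM as $T^*\to0$.

| | Density jump | $z_{\rm t}$ | $\rho_{\rm l}^*$ | $\rho_{\rm g}^*$ |
|---|---|---|---|---|
| One-loop theory | Maxwell construction | $L^{5/2}/60\pi^2$ | $4L^{5/2}/15\pi^2$ | $\rho_{\rm l}^*\,e^{-1/(2T^*)}$ |
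| Exact | proved | $L^{5/2}/60\pi^2$ | $4L^{5/2}/15\pi^2$ | tends to $0$, at least $cL^5T^{*3/2}$ |

The one-loop liquid branch is correct to leading order. The one-loop gas branch violates (25) by an exponentially large factor, because it omits the ion pairs whose importance was stressed in [2, 4]. Equation (24) also shows that the liquid density grows without bound on cooling, whereas in the RPM it is limited by close packing. The resemblance between the two coexistence curves found in [6] therefore cannot persist to low temperatures.

To conclude, we have proved that electrostatic interactions alone produce a first-order gas-liquid transition in the URPM. We have obtained the exact leading behaviour of the transition activity and of the liquid density, together with two-sided bounds on the gas density. The exponents in the error terms were not optimized, and the value of $T_0^*$ supplied by the proof lies far below the simulated temperatures. The argument does not reach the critical point, whose exact location and universality class remain open.

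**References**

1. Coslovich D., Hansen J.-P., Kahl G., Soft Matter, 2011, **7**, 1690.
2. Coslovich D., Hansen J.-P., Kahl G., J. Chem. Phys., 2011, **134**, 244514.
3. Caillol J.-M., Levesque D., Preprint arXiv:1405.4812, 2014.
4. Nikoubashman A., Hansen J.-P., Kahl G., J. Chem. Phys., 2012, **137**, 094905.
5. Warren P.B., Masters A.J., J. Chem. Phys., 2013, **138**, 074901.
6. Patsahan O., Condens. Matter Phys., 2015, **18**, 24601.
7. Ruelle D., Phys. Rev. Lett., 1971, **27**, 1040.
8. Lebowitz J.L., Mazel A., Presutti E., J. Stat. Phys., 1999, **94**, 955.
9. He Q., Jauslin I., Lebowitz J., Peled R., Preprint arXiv:2510.24825, 2025.
10. Dereudre D., Renaud-Chan C., Preprint arXiv:2602.11078, 2026.
11. OpenAI, *A continuum temperature singularity for a radial pair potential* and *A radial continuum phase transition with algebraic decay*, Preprints, github.com/openai/math, 2026.
12. Fröhlich J., Park Y.M., Commun. Math. Phys., 1978, **59**, 235.
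13. Kennedy T., Commun. Math. Phys., 1983, **92**, 269.
14. Ginibre J., Commun. Math. Phys., 1970, **16**, 310.
15. Zahradník M., Commun. Math. Phys., 1984, **93**, 559.
16. Kotecký R., Shlosman S.B., Commun. Math. Phys., 1982, **83**, 493; Biskup M., Kotecký R., Preprint arXiv:math-ph/0505011, 2005.
17. Shapley L.S., Int. J. Game Theory, 1971, **1**, 11.
18. Brudnyi Yu.A., Ganzburg M.I., Math. USSR Izv., 1973, **7**, 345.
19. Timár Á., Proc. Amer. Math. Soc., 2013, **141**, 475; arXiv:0711.1713.

**Перехід газ-рідина в ультрам'якій обмеженій примітивній моделі: строга теорія**

Доведено, що за достатньо низьких температур ультрам'яка обмежена примітивна модель зазнає фазового переходу першого роду газ-рідина. Знайдено точну низькотемпературну асимптотику активності в точці переходу та густини рідини, а також двосторонні оцінки густини газу.
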